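# S-duality and free fields for the chiral algebras of N=4 super Yang–Mills theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every simple Lie algebra 𝔤 we identify the BRST vertex algebra V(𝔤) of four-dimensional N=4 super Yang–Mills theory with an explicit free-field algebra that depends only on the Weyl group. This proves the S-duality isomorphism V(𝔤) ≅ V(𝔤^∨), in particular for 𝔰𝔬(2n+1) and 𝔰𝔭(2n). It also proves the free-field realization and the formula for the R-filtration conjectured by Bonetti, Meneghelli and Rastelli for these theories, and the strong generation conjecture of Beem et al. in types B and C. The identification rests on the mechanism of Malikov and Schechtman's chiral Poincaré duality.

## 1. Introduction

### 1.1 The algebra

Let 𝔤 be a complex semisimple Lie algebra with adjoint group G, Cartan subalgebra 𝔱 of dimension r, and Weyl group W. Fix an invariant form ( , ) that is positive on a compact real form, and a real orthonormal basis of that real form. Take 𝔤-valued even fields γ, β and odd fields b, c with

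$$\beta^a(z)\gamma^{a'}(w)\sim\frac{\delta^{aa'}}{z-w},\qquad b^a(z)c^{a'}(w)\sim\frac{\delta^{aa'}}{z-w},\qquad \psi:=\partial c .$$

The *letters* are the components of γ, β, b, ψ and their derivatives. Let C be the algebra of G-invariant Wick polynomials in the letters, and Q the BRST differential. The chiral algebra of [BLL] is

$$V(\mathfrak g)=H^\bullet(C,Q).$$

We use four gradings:

- the conformal weight h, equal to ½ for γ, β and 1 for b, ψ, ∂;
- the charge j = #γ − #β;
- the ghost number #ψ − #b;
- the *level* h − j/2.

Undifferentiated γ has level 0. All other letters, called *higher letters*, have positive integer level. The *degree* of a monomial is its number of letters. The R-filtration R_mV consists of the classes with a representative of degree at most m.

Each P ∈ ℂ[𝔤]^G gives a cocycle P(γ). The cocycles

$$e=\tfrac12(\gamma,\gamma),\qquad f=\tfrac12(\beta,\beta),\qquad (\gamma,b),\qquad (\gamma,\psi)$$

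generate a small N=4 superconformal algebra. It contains (γ,β), (β,b), (β,ψ) and the conformal vector [BLL]. Let P_1,…,P_r be basic invariants, of degrees d_k. The *Casimir multiplet* of P_k is the finite-dimensional space generated from P_k(γ) by the derivations f_{(0)}, (β,b)_{(0)} and (β,ψ)_{(0)}.

### 1.2 The problems and previous results

Three statements are expected.

1. Montonen–Olive duality predicts V(𝔤) ≅ V(𝔤^∨). The two BRST complexes are different.
2. Bonetti, Meneghelli and Rastelli [BMR] conjecture that V(𝔤) embeds in r copies of the βγbc system, and that this embedding computes the R-filtration.
3. Conjecture 3 of [BLL] proposes that the Casimir multiplets strongly generate V(𝔤). According to [BMR], some 𝔤 need further strong generators.

The best previous results known to me are the following.

- Huang, Ren and Wang [HRW] proved that the flavored Schur indices, that is, the supercharacters, agree for B_n and C_n.
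- He [He] proved statement 3 for 𝔰𝔩_N.
- Adamović [Ad] found the rank-one free-field realization. Arakawa, Kuwabara and Möller [AKM] constructed type A algebras with such a realization from Hilbert schemes, using a different BRST complex.
- Beem and Garner [BG] established Hodge theory for C.
- Arakawa, Dai and Song [ADS] determined BRST reductions by localization when the gauge group acts generically freely. This excludes the adjoint representation.

For the larger 1/16-BPS complex, classical S-duality is false [CL].

### 1.3 Results

Let 𝔱° be the complement of the root hyperplanes, with orthonormal coordinates x_i. Let A be the βγ-system of 𝔱° tensored with symplectic fermions. Its elements are Wick polynomials in ∂ⁿx_i (n≥1) and ∂ⁿp_i, ∂ⁿb_i, ∂ⁿψ_i (n≥0), with coefficients in ℂ[𝔱°], and

$$p_i(z)x_k(w)\sim\frac{\delta_{ik}}{z-w},\qquad b_i(z)\psi_k(w)\sim\frac{\delta_{ik}}{(z-w)^2}.$$

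Grade and filter A like C, with x, p in place of γ, β. A function homogeneous of degree m ∈ ℤ counts as m letters x.

Put π = ∏_{α>0} α(x) and φ = log π. Subscripts on functions denote partial derivatives, and repeated indices are summed. Define

$$F=\tfrac12\,p_ip_i-{:}\varphi_i\,\partial p_i{:}-\varphi_{ik}\,b_i\psi_k ,\qquad \mathcal W=\{a\in A^W:\ F_{(0)}^{\,m}a=0\ \text{ for some } m\}.$$

Since F_{(0)} is a derivation, 𝒲 is a vertex algebra. It depends only on the reflection group W ⊂ O(𝔱), because dφ is unchanged when the roots are rescaled.

**Theorem 1.** Let 𝔤 be simple.

(a) There is an isomorphism of vertex algebras HC: V(𝔤) → 𝒲 preserving h, j and the ghost number. It sends P(γ), f, (γ,b), (γ,ψ) to P|_𝔱, F, x_ib_i, x_iψ_i.

(b) The Casimir multiplets generate V(𝔤) as a vertex algebra.

(c) The R-filtration is induced from A. Restriction to 𝔱 is injective on the relative Lie superalgebra cohomology H^•(𝔤[z]⊗Λ(θ_1,θ_2), 𝔤), and its image is gr 𝒲.

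(d) V(𝔤) embeds in r copies of the βγbc system, with even pairs (y_k, s_k) and odd pairs (η_k, ζ_k), so that

$$P_k(\gamma)\mapsto y_k,\qquad(\beta,b)\mapsto\sum_k s_k\eta_k,\qquad(\gamma,\psi)\mapsto\sum_k\big(d_k\,y_k\partial\zeta_k+(d_k-1)\,\partial y_k\,\zeta_k\big).$$

The R-filtration is induced by giving y_k, η_k degree d_k and s_k, ζ_k degree 2−d_k.

**Corollary 2 (S-duality).** V(𝔤) ≅ V(𝔤^∨) as graded, R-filtered vertex algebras. The Lie superalgebra cohomologies in (c) for 𝔤 and 𝔤^∨ are isomorphic. In particular the Macdonald index

$$\int_{G_{\rm cpt}}\prod_{n\ge0}\frac{\det(1-q^{n+1}\mathrm{Ad}\,g)\,\det(1-uvq^{n}\mathrm{Ad}\,g)}{\det(1-uq^{n}\mathrm{Ad}\,g)\,\det(1-vq^{n}\mathrm{Ad}\,g)}\,dg\tag{1}$$

is the same for SO(2n+1) and Sp(2n).

The Schur identity of [HRW] is the case uv = q of the last assertion.

**Corollary 3.** In types B and C, the Casimir multiplets strongly generate V(𝔤).

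I do not prove finite strong generation in types D–G, and I do not determine the associated variety.

### 1.4 Method

Malikov and Schechtman [MS] prove chiral Poincaré duality from two facts.

- Singular vectors of a module over the chiral de Rham algebra lie in weight zero (Lemma 10.2 there).
- The graded dual is again a module, so a pairing is controlled by its weight-zero part (§11–12 there).

Section 5 uses these two ideas to force a nondegenerate pairing between 𝒲 and the algebra generated by the Casimir multiplets. The description as an 𝔰𝔩_2-integrable part is modelled on [MS, §13]. Injectivity is proved in Section 3 from a Hermitian version of the contravariant pairing.

## 2. The contravariant form and Hodge theory

The lemma in this section is due to Beem and Garner [BG]. I include a proof of the form needed here.

Write u(z) = Σ u_m z^{−m−h(u)}. For corresponding components, [β_m,γ_n] = δ_{m+n,0} and {b_m,ψ_n} = mδ_{m+n,0}. On C the terms of Q containing c_0 or b_0 vanish, so

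$$Q=\kappa_1\sum\frac1l\,(\psi_l,[\gamma_m,\beta_n])+\kappa_2\sum\frac1{lm}\,(\psi_l,[\psi_m,b_n]).$$

The sums run over nonzero indices with l+m+n = 0, and κ_1, κ_2 are nonzero real constants. The three factors of each term supercommute, because the structure constants are totally antisymmetric. Write Q = d + δ, where d raises the degree by one and δ lowers it by one.

Let ρ be the automorphism γ↦β, β↦−γ, ψ↦b, b↦−ψ. The Fock space has a positive definite Hermitian form with

$$u_m^\dagger=-\operatorname{sgn}(m)\,(\rho u)_{-m}\qquad(u=\gamma^a,\beta^a,b^a,\psi^a).\tag{2}$$

Different degrees are orthogonal.

**Lemma 4.** {Q,Q†} = 2{d,d†} on C.

*Proof.* The group SL_2 rotating (ψ,b) acts on C. The derivation b↦ψ, ψ↦0 sends Q to

$$\kappa_2\sum \frac{n}{lmn}(\psi_l,[\psi_m,\psi_n]).$$

This vanishes, because (ψ_l,[ψ_m,ψ_n]) is symmetric in l, m, n and l+m+n = 0. So Q is the highest vector of a doublet. Every nonzero element of the doublet is conjugate to Q, hence has square zero. The bosonic part of ρ fixes Q, so Q′ = ρQρ^{-1} = d′+δ′ lies in the doublet. Therefore {Q,Q′} = 0.

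By (2), the adjoint of the term of Q with indices (l,m,n) is sgn(lmn) times the term of Q′ with indices (−l,−m,−n). Thus d† = δ′ and δ† = −d′. The components of {Q,Q′} = 0 of degrees 0, 2 and −2 now read

$$\{d,d^\dagger\}=\{\delta,\delta^\dagger\},\qquad\{d,\delta^\dagger\}=0,\qquad\{\delta,d^\dagger\}=0 .$$

The lemma follows. ∎

The h-weight spaces of C are finite-dimensional. Let Π be the orthogonal projection onto the common kernel of the two Laplacians. It preserves degree, and it gives the harmonic representative of both Q-cocycles and d-cocycles. Hence

$$\operatorname{gr}_R V(\mathfrak g)=H(\mathfrak g):=H^\bullet(C,d).\tag{3}$$

## 3. Restriction to the Cartan subalgebra is injective

Write K(𝔤) for the supercommutative algebra C with differential d. Up to nonzero constants, d is obtained by differentiating the rules

$$\gamma\mapsto[c,\gamma],\qquad\beta\mapsto[c,\beta],\qquad b\mapsto[\gamma,\beta]+[c,b],\qquad c\mapsto\tfrac12[c,c]$$

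and deleting the terms with undifferentiated c. This is the Chevalley–Eilenberg complex of the pair (𝔤[z]⊗Λ(θ_1,θ_2), 𝔤).

The definition makes sense for reductive Lie algebras, and restriction to a reductive subalgebra is a chain map. The differential is linear over B = ℂ[𝔤]^G, and it vanishes on K(𝔱).

Let 𝔩 ⊃ 𝔱 be a Levi subalgebra with group L. Let 𝔩° be the set of x ∈ 𝔩 such that ad x is invertible on 𝔩^⊥, and put B_𝔩 = ℂ[𝔩°]^L.

**Lemma 5.** B_𝔩 is étale over B, and restriction is a quasi-isomorphism

$$K(\mathfrak g)\otimes_BB_{\mathfrak l}\longrightarrow K(\mathfrak l)\otimes_{\mathbb C[\mathfrak l]^L}B_{\mathfrak l}.$$

For 𝔩 = 𝔱, compare the discriminant localization in [KLM].

*Proof.* The map G×^L𝔩° → 𝔤 is étale. It takes closed orbits isomorphically onto closed orbits, since the centralizer of a semisimple element of 𝔩° is connected and lies in L. By Luna's fundamental lemma [Lu], B_𝔩 is étale over B and

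$$G\times^L\mathfrak l^\circ=\mathfrak g\times_{\operatorname{Spec}B}\operatorname{Spec}B_{\mathfrak l}.$$

So the source consists of the L-invariant polynomials in the 𝔤-valued higher letters, with coefficients in ℂ[𝔩°].

Filter both sides by the number of higher letters. This filtration is finite at each level. Up to nonzero constants, the leading differential is

$$\partial^n\gamma\mapsto[\partial^nc,\gamma]\quad(n\ge1),\qquad\partial^nb\mapsto[\gamma,\partial^n\beta]\quad(n\ge0).$$

Since ad γ is invertible on 𝔩^⊥, the 𝔩^⊥-components of the higher letters form a Koszul resolution of ℂ[𝔩°]. Taking L-invariants is exact, so the associated graded map is a quasi-isomorphism. Hence so is the map itself. ∎

**Proposition 6.** For every semisimple 𝔤, the restriction res: H(𝔤) → K(𝔱) is injective.

*Proof.* We use induction on dim 𝔤, the case 𝔤 = 0 being trivial. Let I be the kernel.

For a proper Levi subalgebra 𝔩 ⊃ 𝔱, the map H(𝔩) → K(𝔱) is injective, by induction and the Künneth formula. So I restricts to zero in H(𝔩), and Lemma 5 gives I⊗_B B_𝔩 = 0. The images of these Spec B_𝔩 cover Spec B ∖ {0}. Hence every element of I is killed by a power of e.

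Now consider the modes E = e_{(−1)} and Φ = f_{(1)}, which commute with Q. Split them by the amount they change the degree, as E = E_2+E_0 and Φ = Φ_{−2}+Φ_0:

$$E_2=\tfrac12(\gamma_{-1/2},\gamma_{-1/2}),\qquad E_0=\sum_{m>0}(\gamma_{-m-1},\gamma_m),$$

$$\Phi_{-2}=\tfrac12(\beta_{1/2},\beta_{1/2}),\qquad\Phi_0=\sum_{m>0}(\beta_{-m},\beta_{m+1}).$$

The commutation relations and (2) give

$$[\Phi,E]=j+\tfrac12\dim\mathfrak g,\qquad E_2^\dagger=\Phi_{-2},\qquad E_0^\dagger=-\Phi_0 .$$

On harmonic vectors, ΠE and ΠΦ represent the actions of E and Φ on V(𝔤), so they satisfy the same commutation relation. Let v be harmonic, of fixed degree and charge j. Since Π preserves degree,

$$\langle v,\Pi\Phi\,\Pi Ev\rangle=\langle\Pi(E_2-E_0)v,\Pi(E_2+E_0)v\rangle=\|\Pi E_2v\|^2-\|\Pi E_0v\|^2 .$$

Similarly ⟨v, ΠEΠΦv⟩ = ‖ΠΦ_{−2}v‖² − ‖ΠΦ_0v‖². Subtracting gives

$$\|\Pi E_2v\|^2+\|\Pi\Phi_0v\|^2=\big(j+\tfrac12\dim\mathfrak g\big)\|v\|^2+\|\Pi E_0v\|^2+\|\Pi\Phi_{-2}v\|^2.\tag{4}$$

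The top components E_2 and Φ_0 commute with d. On K(𝔤), E_2 is multiplication by e, and Φ_0 is the derivation ∂ⁿγ ↦ n∂^{n−1}β. They commute with each other and with res, so they preserve I. Also I is homogeneous for all our gradings and is stable under the SL_2 rotating (γ,β).

Suppose I ≠ 0. Choose a nonzero homogeneous v_0 ∈ I of minimal conformal weight. By the SL_2 symmetry we may assume its charge is nonnegative. Since Φ_0 lowers the weight, Φ_0v_0 = 0.

Let v be the harmonic representative of the last nonzero class e^m v_0. Then ΠE_2v = ΠΦ_0v = 0, and v has nonnegative charge. This contradicts (4). ∎

Without derivatives and ghosts, Proposition 6 says that the ring of invariant functions on the commuting scheme is reduced. That case is a theorem of Li, Nadler and Yun [LNY].

## 4. A chiral Harish-Chandra homomorphism

Let T be the torus with Lie algebra 𝔱. Then X = G/T × 𝔱° is an étale W-cover of the regular semisimple locus of 𝔤. The βγ-system extends to X [MSV]: one allows coefficients in ℂ[X], and Wick's rule still applies.

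Let C̃ ⊃ C be the resulting G-invariant complex. Filter it by degree minus ghost number. This filtration is preserved by Q and is finite for fixed (h,j). Its associated graded complex is K(𝔤)⊗_B ℂ[𝔱°].

A vector field ξ on 𝔱° extends uniquely to an equivariant map ξ: X → 𝔤. At x ∈ 𝔱°, equivariance shows that its derivative is

$$\nabla\xi=\nabla_{\mathfrak t}\,\xi\ \text{ on }\mathfrak t,\qquad\nabla\xi=\alpha(\xi)/\alpha(x)\ \text{ on }\mathfrak g_\alpha.\tag{5}$$

Level 0 of C̃ is ℂ[𝔱°]. Level 1 is spanned by β_ξ = :(β,ξ):, (∂γ,ξ), (b,ξ) and (ψ,ξ).

All these elements are cocycles. At level 0 this follows from the ghost number. For level 1, let θ be a Chevalley involution with θ|_𝔱 = −1. The automorphism

$$(\gamma,\beta,b,c)\mapsto(-\theta\gamma,-\theta\beta,\theta b,\theta c)$$

commutes with Q and lifts to X as (gT,x) ↦ (θ(g)T,x). At level 1 it acts by +1 in ghost number 0 and by −1 in ghost numbers ±1. So Q vanishes at level 1.

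Let ε_i be the gradient on X of the function x_i. It is the extension of the i-th coordinate vector field of 𝔱°. Put

$$\beta_i=\beta_{\varepsilon_i},\qquad p_i=\beta_i-\partial\varphi_i,\qquad b_i=(b,\varepsilon_i),\qquad\psi_i=(\psi,\varepsilon_i).$$

**Lemma 7.** These formulas define a W-equivariant homomorphism of vertex algebras ι: A → C̃. It is a filtered quasi-isomorphism when A is given the zero differential.

*Proof.* By (5), the derivative of ε_k along ε_i vanishes, and (∂ε_i,ε_k) = 0. Wick's rule then gives all the required OPEs except that of p_i with p_k.

In β_i(z)β_k(w) only the double contraction is singular. It equals −tr(∇ε_i(z)∇ε_k(w))/(z−w)². Invariant functions and 1-forms on X are determined by their restrictions to 𝔱°. So (5) gives, with α(z) = α(x(z)) and α_i = ∂α/∂x_i,

$$\beta_i(z)\beta_k(w)\sim-\frac2{(z-w)^2}\sum_{\alpha>0}\frac{\alpha_i\alpha_k}{\alpha(z)\alpha(w)} .$$

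The corrections −∂φ_i and −∂φ_k add −(φ_{ik}(z)+φ_{ik}(w))/(z−w)², where φ_{ik} = −Σ_{α>0} α_iα_k/α². Therefore

$$p_i(z)p_k(w)\sim\frac1{(z-w)^2}\sum_{\alpha>0}\alpha_i\alpha_k\Big(\frac1{\alpha(z)}-\frac1{\alpha(w)}\Big)^2\sim0 .$$

Thus ι is a filtered, W-equivariant homomorphism into the cocycles. By construction res∘gr ι is the identity. Lemma 5 for 𝔩 = 𝔱 shows that gr ι is a quasi-isomorphism. ∎

Define HC as the composite V(𝔤) → H(C̃)^W ≅ A^W.

By Lemma 7, a cocycle u of degree at most m can be written ι(a)+Qu′, with a of degree at most m and u′ of degree at most m−1. Comparing leading terms shows that gr HC = res under (3). Proposition 6 therefore gives

$$\mathrm{HC}\ \text{is injective, and}\quad R_mV=\mathrm{HC}^{-1}(R_mA).\tag{6}$$

Since γ = x_iε_i, the images of P(γ), (γ,b) and (γ,ψ) are as stated in Theorem 1(a).

**Lemma 8.** HC(f) = F.

*Proof.* For u ∈ ℂ[𝔱°] put 𝓛u = ½u_{ii}+φ_iu_i. By (5), this is half the Laplacian of u on X. Since ε_k is the gradient of x_k, half its Laplacian is ∇φ_k.

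Wick's rule in C̃ now gives

$$f_{(0)}u=\beta_{\nabla u}={:}p_iu_i{:}+u_i\,\partial\varphi_i,\qquad f_{(1)}u=\mathcal Lu,$$

$$f_{(1)}b_k=\varphi_{ki}b_i,\qquad f_{(1)}\psi_k=\varphi_{ki}\psi_i,\qquad f_{(1)}\beta_k=\beta_{\nabla\varphi_k}.$$

The first line uses (∂ε_i,ε_k) = 0. The modes f_{(n)} with n≥2 kill u, b_k, ψ_k and β_k.

The same formulas hold for F in A. For u, b_k and ψ_k this is immediate from Wick's rule. For β_k = p_k+∂φ_k, note that F(z)p_k(w) has only a simple pole. Also π is harmonic, so

$$\mathcal L\varphi_k=\tfrac12(\varphi_{ii}+\varphi_i\varphi_i)_k=\tfrac12(\pi_{ii}/\pi)_k=0 .$$

Hence F_{(2)}β_k = 2𝓛φ_k = 0 and F_{(1)}β_k = ∂(𝓛φ_k)+F_{(0)}φ_k = β_{∇φ_k}.

By skew-symmetry, HC(f)−F is killed by the modes x_{i(n)} for n≥0, and by p_{i(n)}, b_{i(n)}, ψ_{i(n)} for n≥1. Up to nonzero scalars, these modes are the partial derivatives with respect to all the higher letters. So HC(f)−F is a function. It has level 2, so it is zero. ∎

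## 5. The image, by chiral duality

Identify V = V(𝔤) with its image in A^W. Let U ⊂ V be the vertex subalgebra generated by the Casimir multiplets. Equivalently, U is generated by ℂ[𝔱]^W, F, x_ib_i and x_iψ_i. Since f_{(0)} is locally nilpotent on V,

$$U\subset V\subset\mathcal W .$$

The conformal vector of C lies in U. It is also a conformal vector for C̃, hence for A. The gradings h and j are given by modes of U, so U-submodules of A are bigraded.

**Lemma 9.** Every nonzero U-submodule M ⊂ A^W contains 1.

*Proof.* Take a nonzero homogeneous a ∈ M of minimal level, and let σ ∈ gr A be its leading term. We first show that a has level 0, as in [MS, Lemma 10.2].

For each basic invariant P, the algebra U contains P, f_{(0)}P, (β,b)_{(0)}P and (β,ψ)_{(0)}P. Their leading terms are

$$P,\qquad P_ip_i,\qquad P_ib_i,\qquad P_i\psi_i ,$$

where the subscript i denotes a partial derivative. Their level-lowering modes kill a. These are the modes (n) with n≥0 for P, and with n≥1 for the other three. So the corresponding single-contraction operators on gr A kill σ.

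If u depends only on undifferentiated letters ℓ, its single-contraction operator is

$$u_{(n)}=\sum_\ell\sum_{m\ge0}\pm\frac1{m!}\,\partial^m\Big(\frac{\partial u}{\partial\ell}\Big)\,\ell_{(n+m)} .$$

The Jacobian matrix of the basic invariants is invertible on 𝔱°. Descending induction on n therefore gives x_{i(n)}σ = 0 for n≥0. It then gives p_{i(n)}σ = b_{i(n)}σ = ψ_{i(n)}σ = 0 for n≥1. So σ contains no higher letter, and a is a function.

Multiplying by a power of π², we find a nonzero homogeneous P ∈ ℂ[𝔤]^G in M, say of degree m. If m = 0 we are done.

Otherwise let P̄ be its complex conjugate in the real basis. The field P̄(β) is a nonzero multiple of f_{(0)}^m P̄(γ), so it lies in U. The full contraction P̄(β)_{(m−1)}P(γ) is the constant obtained by applying the differential operator with symbol P̄ to P. This constant is positive, so 1 ∈ M. ∎

Full contractions play a similar role in [ADS].

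**Lemma 10.** The conformal weights of 𝒲 are nonnegative, 𝒲_0 = ℂ, and L_1𝒲_1 = 0.

*Proof.* The operators e_{(0)}, f_{(0)} and j span a copy of 𝔰𝔩_2 that commutes with L_0 and L_1. The operator e_{(0)} lowers the level, and f_{(0)} is locally nilpotent on 𝒲 by definition. So 𝒲 is an integrable 𝔰𝔩_2-module, and its charges are symmetric under j ↦ −j. Since levels are nonnegative integers, h ≥ |j|/2 on 𝒲.

Consequently 𝒲_0 consists of functions killed by F_{(0)}, and these are the constants. Likewise 𝒲_{1/2} is a sum of doublets whose top components are functions. In particular it has ghost number 0.

To prove that L_1: 𝒲_1 → ℂ vanishes, it suffices to treat an 𝔰𝔩_2-invariant a ∈ 𝒲_1 of ghost number 0. We have (γ,β)_{(1)}a = 0, because 𝒲_0 contains no triplet. We also have (γ,b)_{(1)}a = (β,ψ)_{(1)}a = 0, because these elements lie in 𝒲_{1/2} and have ghost number ∓1. The N=4 relation

$$\{(\gamma,b)_{(1)},(\beta,\psi)_{(1)}\}=\pm L_1+\mathrm{const}\cdot(\gamma,\beta)_{(1)}$$

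now gives L_1a = 0. ∎

**Proposition 11.** U = V = 𝒲.

*Proof.* We use two standard facts.

- The graded dual of a module graded by L_0, with weights bounded below, is again a module ([FHL, §5.2], [MS, §11]). The modes act by transposes of the coefficients of Y(e^{zL_1}(e^{iπ}z^{-2})^{L_0}u, z^{-1}), with Koszul signs. The weight spaces of the module need not be finite-dimensional.
- If a vector λ of a U-module satisfies L_{−1}λ = 0, then u ↦ u_{(−1)}λ is a map of U-modules [Li, §3].

Let λ be the element of the graded dual 𝒲′ that is supported on 𝒲_0 and has λ(1) = 1. By Lemma 10, L_{−1}λ = λ∘L_1 = 0. So we obtain a weight-preserving module map U → 𝒲′, that is, a contravariant pairing

$$U\times\mathcal W\to\mathbb C,\qquad(1,1)\mapsto1 .$$

Its kernel in 𝒲 is a U-submodule that does not contain 1. By Lemma 9 this kernel is zero. Hence

$$\dim\mathcal W_h\le\dim U_h<\infty\qquad\text{for every }h.$$

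Since U ⊂ 𝒲, the two are equal. ∎

Together with (3), (6) and Proposition 6, this proves parts (a), (b) and (c) of Theorem 1.

## 6. The polynomial free-field realization

Adjoin fields c_i with ψ_i = ∂c_i. This embeds A in the chiral de Rham algebra Ω^{ch}(𝔱°), with b_i in the role of dx_i. The chiral de Rham differential is 𝐝 = (p_ib_i)_{(0)}, so 𝐝x_i = b_i and 𝐝c_i = p_i.

By the coordinate invariance of Ω^{ch} and 𝐝 [MSV], any étale coordinates y_k give a βγbc system

$$y_k,\qquad\eta_k=\mathbf dy_k,\qquad\zeta_k=\frac{\partial x_i}{\partial y_k}\,c_i,\qquad s_k=\mathbf d\zeta_k .$$

Take the y_k to be the basic invariants. These fields generate Ω^{ch}(𝔱/W), which is a subalgebra of Ω^{ch}(𝔱°/W) = Ω^{ch}(𝔱°)^W. Call its elements *regular*. By Proposition 11, it suffices to show that the generators of U are regular.

The y_k are regular, and so is x_ib_i = 𝐝e. Euler's formula gives

$$x_i\psi_i=\sum_k\big(d_k\,y_k\partial\zeta_k+(d_k-1)\,\partial y_k\,\zeta_k\big).$$

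It remains to treat F. We have

$$F=\mathbf d\Lambda,\qquad\Lambda=\tfrac12c_ip_i-\varphi_i\psi_i .$$

Regularity of Λ means that its Wick coefficients have no poles. This can be checked étale-locally at the generic point of each component of the discriminant.

Choose orthonormal coordinates in which the corresponding wall is x_1 = 0, and write x = x_1. Then y = x²/2, x_2, …, x_r are étale coordinates on 𝔱/W there. We have φ = log x + χ, where dχ is regular in these coordinates.

Let η, ζ, s be the fields belonging to y. Then c_1 = xζ and p_1 = :xs: + :ηζ:/x. Wick's rule gives

$$c_1p_1=2\,{:}y\zeta s{:}-\partial\zeta+2\zeta\,\partial x/x,\qquad\psi_1/x=\partial\zeta+\zeta\,\partial x/x .$$

The poles cancel:

$$\tfrac12c_1p_1-\psi_1/x={:}y\zeta s{:}-\tfrac32\,\partial\zeta .$$

The term χ_1ψ_1 = (∂χ/∂y)(2y∂ζ+ζ∂y) is regular, and so are the terms of Λ with i>1. Hence Λ and F are regular, and V ⊂ Ω^{ch}(𝔱/W).

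Next we compute the image of (β,b) = f_{(0)}(γ,b). It is

$$F_{(0)}\mathbf de=\mathbf d\big({:}p_ix_i{:}-\varphi_i\partial x_i\big)=p_ib_i-\mathbf d(\varphi_i\partial x_i).$$

The Jacobian determinant of the y_k is a nonzero multiple of π. Wick's rule therefore gives Σ_k ζ_{k(−1)}η_k = c_ib_i − φ_i∂x_i. Applying 𝐝 shows that the image of (β,b) is Σ_k s_kη_k.

Finally, give c_i degree 1. Then y_k and η_k have degree d_k, while ζ_k and s_k have degree 2−d_k. The leading terms of these fields and their derivatives are algebraically independent in the supercommutative sense. So the degree filtration restricts on Ω^{ch}(𝔱/W) to the monomial filtration described in (d). Together with (6), this completes the proof of Theorem 1. ∎

## 7. Proofs of the corollaries

*Proof of Corollary 2.* Identify 𝔱^∨ = 𝔱^* with 𝔱 by the invariant form, and give 𝔤^∨ the corresponding form. The Weyl groups and the root hyperplanes then coincide. Hence A, F and 𝒲 are the same for 𝔤 and 𝔤^∨. Parts (a) and (c) of Theorem 1 give the two isomorphisms.

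Give the letters ∂ⁿγ, ∂ⁿβ, ∂ⁿb, ∂ⁿψ the weights uqⁿ, vqⁿ, uvqⁿ, q^{n+1} respectively. Both d and res preserve these weights. The integral (1) is the graded Euler characteristic of K(𝔤), and hence of H(𝔤) = gr 𝒲. ∎

*Proof of Corollary 3.* By Corollary 2 it suffices to treat 𝔰𝔬_N with N = 2n+1. The rank-parameter argument below is the one used in type A in [He].

Let 𝒯 be the complex of nonempty signed cyclic words in the letters, with differential d. We use the following cyclic homology computation [He, §2.2]: H(𝒯) is spanned by the derivatives of the multiplets of tr γ^k for k≥1.

The involution induced by minus the transpose acts on the k-th multiplet by (−1)^k. Let 𝒯_+ be its fixed subcomplex. Then H(Sym 𝒯_+) is generated by the derivatives of the multiplets with k even.

By the invariant theory of O_N = SO_N×{±1}, the evaluation map Sym 𝒯_+ → C(𝔰𝔬_N) is bijective in any fixed conformal weight for large odd N. Use the form −½tr. Wick's rule expresses Q and all n-th products of multi-traces as multi-traces with coefficients polynomial in N. Hence

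$$\mathcal C=(\operatorname{Sym}\mathcal T_+)[N]$$

is a differential vertex algebra over ℂ[N]; its axioms hold because they hold for all large odd N. It maps to every C(𝔰𝔬_N), and its leading differential d does not involve N.

The multiplets are Q-cocycles in 𝒞. By induction on degree, H(𝒞) is therefore spanned over ℂ[N] by normally ordered products of their derivatives. The image of H(𝒞) in V(𝔰𝔬_N) is a vertex subalgebra containing the Casimir multiplets. By Theorem 1(b) it is all of V(𝔰𝔬_N). So the multiplets of tr γ^k, for all even k, strongly generate V(𝔰𝔬_N).

It remains to remove the multiplets with k>2n. Let C_1(V) be the span of ∂V and of the products a_{(−1)}a′ with a, a′ of positive weight. A homogeneous set of positive weight strongly generates V exactly when it spans V_{>0} modulo C_1(V).

For k>2n, the element tr γ^k is a polynomial in lower traces, so it lies in C_1(V). The derivations defining its multiplet preserve C_1(V). So the whole multiplet can be discarded, which leaves the Casimir multiplets. ∎
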